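# Invariance of plurigenera up to a fixed twist in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Plurigenera can jump in smooth projective families of positive or mixed characteristic. We prove that, in every dimension and characteristic, all pluricanonical forms on the special fibre lift after multiplication by one fixed section of one fixed ample line bundle. Hence the canonical volume, the numerical dimension, general type and pseudoeffectivity of the canonical class are deformation invariant over any base. The same holds for log smooth pairs, and we prove semicontinuity for arbitrary degenerations. Together with the existence of good minimal models in characteristic zero, this gives invariance of the Kodaira dimension under good reduction.

## 1. Introduction

### Previous results

For smooth complex projective families, Siu [Si1, Si2] proved that the plurigenera $P_m=h^0(mK)$ are constant. Tsuji [Ts] approached this through an inductive construction of metrics on $A+mK$, and singled out the deformation invariance of the pseudoeffectivity of $K$. Păun [Pa] simplified Siu's proof, Takayama [Ta] treated degenerations, and Hacon–McKernan–Xu [HMX] treated log pairs. The Kähler case is the subject of the recent papers [LPWZ, HL].

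If the residue characteristic is $p>0$, Siu's theorem is false: $P_1$ can jump for surfaces [KU]. For mildly singular pairs, all sufficiently divisible plurigenera can jump (Brivio [Br1]), even in general type (Kollár [Ko]).

The remaining question is whether the *growth* of the plurigenera is invariant. For surfaces, Katsura–Ueno [KU] proved invariance of the Kodaira dimension; surface pairs are treated in [EH, BBS]. The higher-dimensional results known to me either assume that the fibres are already minimal, as in [Br2], or need a relative minimal model program. That program is available only in low dimension, and for threefold fibres it needs hypotheses on $p$ and on resolution [HW].

### New results

A *log smooth family* $(X,\Delta)\to T$ is a smooth projective morphism with geometrically connected fibres of dimension $n\ge1$, together with a $\mathbb Q$-divisor $\Delta$ with coefficients in $[0,1]$ and relatively simple normal crossing support. We allow $\Delta=0$. Over a discrete valuation ring (DVR), $X_\eta$ and $X_0$ denote the generic and special fibres.

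**Theorem A.** *Let $R$ be a DVR of residue characteristic $p>0$, and let $(X,\Lambda)$ be a log smooth family over $R$ with $\Lambda$ reduced. There is an ample divisor $A$ on $X$ with the following property. Let*
$$L=m(K_X+\Delta)+B,$$
*where $m\geq 1$, $0\le\Delta\le\Lambda$, $m\Delta$ is integral, and $B$ is a Cartier divisor that is nef on $X_0$. Then*
$$h^0(X_\eta,L)\le h^0(X_0,L)\le h^0(X_\eta,L+A).$$
*If $R$ is complete with algebraically closed residue field, there is moreover a nonzero $\beta\in H^0(X_0,A)$, independent of $L$, such that $\beta s$ lifts to $H^0(X,L+A)$ for every $s\in H^0(X_0,L)$.*

For a $\mathbb Q$-divisor $N$, put $\operatorname{vol}(N)=\lim n!\,h^0(mN)/m^n$, with $m$ sufficiently divisible. The numerical dimension $\kappa_\sigma(N)$ is the largest integer $d\geq0$ such that $\limsup h^0(mN+A)/m^d>0$ for some divisor $A$. It is $-\infty$ if there is no such $d$.

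**Corollary B.** *Let $(X,\Delta)\to T$ be a log smooth family over any connected Noetherian scheme. The following are independent of $t\in T$:*

1. *the volume $\operatorname{vol}(K_{X_t}+\Delta_t+B_t)$, for every fibrewise nef $\mathbb Q$-line bundle $B$;*
2. *whether $K_{X_t}+\Delta_t$ is big, and whether it is pseudoeffective;*
3. *the numerical dimension $\kappa_\sigma(K_{X_t}+\Delta_t)$.*

*Over a DVR as in Theorem A, for $N=K_X+\Delta+B$ and $m$ clearing the denominators of $\Delta$ and $B$,*
$$0\le h^0(X_0,mN)-h^0(X_\eta,mN)=O(m^{n-1}).\tag{1}$$
*If one fibre is of general type, there is a constant $c$ such that*
$$P_m(X_\eta)\le P_m(X_0)\le P_{m+c}(X_\eta)\qquad\text{for all }m\ge1.\tag{2}$$

The exponent in (1) is optimal, so $A$ cannot be removed from Theorem A. In the surface examples of [Br1], $B$ is nef and the difference in (1) grows linearly. Products with curves of genus two give every $n\ge2$.

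**Corollary C.** *Let $(X,\Delta)$ be a log smooth family over a DVR of residue characteristic $p>0$. Then*
$$\kappa(K_{X_\eta}+\Delta_\eta)\le\kappa(K_{X_0}+\Delta_0)\le\kappa_\sigma(K_{X_0}+\Delta_0)=\kappa_\sigma(K_{X_\eta}+\Delta_\eta).$$
*All four numbers are equal if $K_{X_\eta}+\Delta_\eta$ is not pseudoeffective, or if the geometric generic fibre has a good minimal model.*

In mixed characteristic, the last hypothesis concerns only a variety in characteristic zero. It holds for $n\le3$ [KMM]. It holds in all dimensions by the recent preprints [O1, O2]. These state that, in characteristic zero, a projective log canonical $\mathbb Q$-pair with pseudoeffective log canonical divisor has a minimal model, and that nef log canonical divisors are semiample. Granting them, **the Kodaira dimension is invariant under good reduction, in every dimension and for every $p$.**

No other result here uses [O1, O2]. In equal characteristic $p$, I do not prove invariance of $\kappa$ in general; Corollary C reduces it to abundance for the generic fibre.

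The next theorem needs no hypothesis on the singularities or multiplicities of the special fibre.

**Theorem D.** *Let $R$ be a complete DVR with algebraically closed residue field of characteristic $p>0$. Let $X$ be a normal integral scheme, projective and flat over $R$, with smooth geometrically connected generic fibre of dimension $n\geq1$. Let $S_1,\dots,S_r$ be smooth projective varieties birational to distinct components of $(X_0)_{\rm red}$. Then there is an ample divisor $A$ such that*
$$\sum_iP_m(S_i)\le h^0(X_\eta,mK_{X_\eta}+A)\qquad\text{for all }m\ge1.$$
*Moreover $\sum_i\operatorname{vol}(K_{S_i})\le\operatorname{vol}(K_{X_\eta})$, and $\kappa_\sigma(K_{S_i})\le\kappa_\sigma(K_{X_\eta})$ for each $i$.*

For example, if $X_\eta$ is uniruled and of characteristic zero, then all plurigenera of all the $S_i$ vanish. Specializing rational curves does not give this, because uniruled varieties in characteristic $p$ can be of general type.

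### Method

We follow the induction of Siu and Tsuji in Păun's one-tower form, handling the boundary as in Hacon–McKernan [HM]. In characteristic zero, each step lifts *all* sections of an adjoint bundle with a multiplier ideal. This uses vanishing or $L^2$ extension, which are unavailable here.

The main observation is that it suffices to lift *some base point free subsystem of an ample divisor* at each step. The lifted sections define a big and semiample divisor on a blow-up of $X$. Vanishing up to finite covers then lifts the Frobenius-stable sections of the next adjoint divisor. These are again base point free, under a positivity condition that does not depend on the blow-up or the cover. So the induction continues indefinitely. One more lifting step makes the twist uniform. Neither resolution of singularities nor the minimal model program is used for Theorems A and D.

Section 2 adapts arguments of Keeler [Ke], Schwede [Sc] and Blickle–Schwede–Tucker [BST]. Proposition 3.2 is a birational variant of the lifting theorems of [BMP, TY].

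## 2. Frobenius-stable forms

Let $S$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$ of characteristic $p>0$. Fix a very ample divisor $H$ on $S$. Divisors are actual divisors rather than classes, and are integral unless called $\mathbb Q$-divisors. We regard $H^0(S,\omega_S(Q))$ as a space of rational $n$-forms.

Let $\Phi$ be the Cartier operator on rational $n$-forms, that is, the trace of Frobenius. It satisfies $\Phi(f^p\omega)=f\Phi(\omega)$. Write $q=p^e$. For a $\mathbb Q$-divisor $P$ and an effective divisor $G$, put
$$T_G(P)=\sum_{e\ge1}\Phi^eH^0\big(S,\omega_S(\lfloor qP\rfloor-G)\big),\qquad T(P)=\bigcap_{G\ge0}T_G(P).$$
These are subspaces of the finite-dimensional space $H^0(S,\omega_S(\lceil P\rceil))$. Hence $T(P)=T_G(P)$ for some $G$. From the definition,
$$T(P')\subset T(P)\ \text{ if }P'\le P,\qquad T(P-\operatorname{div}f)=f\,T(P).\tag{3}$$

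**Lemma 2.1.** *Let $Q$ be a divisor with $Q-nH$ ample. Let $\Gamma$ be a smooth reduced divisor, possibly zero, and let $G\ge0$ have no component in common with $\Gamma$. For all small rational $\varepsilon>0$, the space $T(Q+\varepsilon\Gamma-\varepsilon G)$ is a base point free subspace of $H^0(S,\omega_S(Q+\Gamma))$.*

*Proof.* Choose $d\ge1$ bounding the multiplicities of $G$ at all points of $S$, and of $G|_\Gamma$ at all points of $\Gamma$. Put $P=Q+\varepsilon\Gamma-\varepsilon G$. Take $\varepsilon<1/d$ so small that $P-nH$ is ample. Then $\lceil P\rceil=Q+\Gamma$. Choose $G_0$ with $T(P)=T_{G_0}(P)$, and set
$$\mathcal F_e=F^e_*\,\omega_S(\lfloor qP\rfloor-G_0).$$
For $1\le i\le n$ and $e\gg0$, Serre vanishing gives
$$H^i(S,\mathcal F_e(-iH))=H^i\big(S,\omega_S(\lfloor q(P-iH)\rfloor-G_0)\big)=0.$$
By Castelnuovo–Mumford regularity, $\mathcal F_e$ is globally generated. It therefore suffices to show that, at any given closed point $x$, the map $\Phi^e:\mathcal F_e\to\omega_S(Q+\Gamma)$ is surjective for $e\gg0$.

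We have $\lfloor qP\rfloor-G_0\ge q(Q+\Gamma)-E_q$, where
$$E_q=(q-\lfloor q\varepsilon\rfloor)\Gamma+\lceil q\varepsilon\rceil G+G_0.$$
Let $f$ be a local equation of $E_q$, expanded in coordinates $x_1,\dots,x_n$ at $x$. The constant term of $\Phi^e(g\,dx_1\wedge\dots\wedge dx_n)$ is the $q$-th root of the coefficient of $(x_1\cdots x_n)^{q-1}$ in $g$. So the map is surjective at $x$ if $f$ contains a monomial with all exponents less than $q$.

If $x\notin\Gamma$, then $\operatorname{mult}_xf\le q\varepsilon d+O(1)<q$ for $q\gg0$. If $x\in\Gamma$, choose coordinates with $\Gamma=(x_1=0)$, and write $f=x_1^ag$ with $x_1\nmid g$. For $q\gg0$,
$$a=q(1-\varepsilon)+O(1)<q,\qquad \operatorname{mult}_x(g|_\Gamma)\le q\varepsilon d+O(1)<q.$$
In both cases the required monomial exists. ∎

**Lemma 2.2.** *There is a nonzero form $\beta_0$ such that, for every divisor $G\ge0$, we have $\beta_0\in T((n+1)H-\varepsilon G)$ for all sufficiently small rational $\varepsilon>0$.*

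*Proof.* As $\varepsilon$ decreases to $0$, these spaces increase and stabilize to a subspace $V_G\subset H^0(S,\omega_S((n+1)H))$. It is nonzero by Lemma 2.1. Since $V_{G+G'}\subset V_G\cap V_{G'}$, a space $V_G$ of least dimension is contained in all the others. Choose $\beta_0\neq0$ in it. ∎

For a finite extension of function fields over $k$, let $\operatorname{Tr}$ denote the Grothendieck trace on rational top forms. It is linear over the smaller field, and is nonzero even for inseparable extensions. By transitivity of traces, it commutes with $\Phi$.

**Lemma 2.3.** *Let $\pi:S'\to S$ be a generically finite surjective morphism from a normal projective variety. Suppose that $\pi^*P$ is an integral Cartier divisor. Then*
$$T(P)\subset\operatorname{Tr}H^0(S',\omega_{S'}(\pi^*P)).$$

*Proof.* Choose a rational $n$-form $\gamma$ on $S'$ with $\operatorname{Tr}\gamma\ne0$. Choose $G_1\ge0$ on $S$ so large that $\gamma\in H^0(\omega_{S'}(\pi^*G_1))$ and $G:=G_1+\operatorname{div}(\operatorname{Tr}\gamma)\ge0$.

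Let $\omega\in H^0(\omega_S(\lfloor qP\rfloor-G))$, and put $f=\omega/\operatorname{Tr}\gamma$. Then $\operatorname{div}f+\lfloor qP\rfloor-G_1\ge0$, so $f\gamma\in H^0(\omega_{S'}(q\pi^*P))$. Hence $\Phi^e(f\gamma)\in H^0(\omega_{S'}(\pi^*P))$, and its trace is $\Phi^e\omega$. Thus the right side contains $T_G(P)$. ∎

## 3. A birational lifting theorem

### Setting for Sections 3–5

Let $(R,\mathfrak m)$ be a complete DVR with residue field $k$ as in Section 2. Let $X$ be a normal integral scheme, projective and flat over $R$, of relative dimension $n$. Let $Z$ be a component of $(X_0)_{\rm red}$, and let $S$ be a smooth projective variety with $k(S)=k(Z)$.

Call a Weil $\mathbb Q$-divisor $N$ on $X$ *admissible* if $Z$ is not in its support. Then
$$H^0(X,N)=\{f:\operatorname{div}f+N\ge0\}\cup\{0\}$$
lies in the DVR $\mathcal O_{X,Z}$. Write $\bar f$ for the image of $f$ in $k(S)$, and put
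$$\operatorname{Res}(N)=\{\bar f:f\in H^0(X,N)\}\subset k(S).$$
Since $H^0(X,N)$ is a free $R$-module of rank $h^0(X_\eta,N)$,
$$\dim_k\operatorname{Res}(N)\le h^0(X_\eta,N).\tag{4}$$

Let $\omega_X$ be the canonical sheaf of $X$ over $R$. At the generic point of $Z$, adjunction gives a residue isomorphism $\omega_X(Z)\otimes k(Z)\cong\Omega^n_{k(S)/k}$. Fix a rational section $\theta$ of $\omega_X(Z)$ that generates it there. Let $K$ be its divisor, so that $K$ is admissible and
$$K\sim K_X+Z.$$
Let $K_S$ be the divisor of the residue $\bar\theta$. We identify a form $f\bar\theta$ with the function $f$. Thus $T(P)\subset H^0(S,K_S+\lceil P\rceil)\subset k(S)$.

**Definition.** Let $P$ be a $\mathbb Q$-divisor on $S$, and let $N$ be an admissible $\mathbb Q$-divisor on $X$.

* Write $P\preceq N$ if there is an integer $r>0$ with the following property: for every divisorial valuation $v$ of $k(S)$, some nonzero $f\in\operatorname{Res}(rN)$ satisfies $v(f)+r\,v(P)\le0$. Here $v(P)$ is the coefficient of $v$ in the pullback of $P$.
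* If $P$ and $N$ are integral, call $(P,N)$ *free* if $\operatorname{Res}(N)$ contains a base point free subspace of $H^0(S,P)$.

Taking products and powers of sections gives the following rules. Relations $\preceq$ can be added, and multiplied by positive rational numbers. They persist if $P$ is decreased or $N$ is increased. Sums of free pairs are free. If $(P,N)$ is free, then $P\preceq N$. In particular,
$$-\operatorname{div}f\preceq N\qquad\text{for }0\ne f\in\operatorname{Res}(N).\tag{5}$$

Every base point free divisor $P$ belongs to a free pair $(P,N)$ with $N\ge0$. Indeed, lift a basis of $H^0(S,P)$ to units of $\mathcal O_{X,Z}$, and let $N$ be the sum of their polar divisors.

### Lifting

For a projective $R$-scheme $Y$, write $H^i_{\mathfrak m}(Y,-)=H^i(R\Gamma_{\mathfrak m}R\Gamma(Y,-))$. Our one deep input is vanishing up to finite covers. It is due to Bhatt [Bh] in mixed characteristic and goes back to Hochster–Huneke [HH] in equal characteristic. The following is a special case of [BMP, Corollary 3.7].

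**Theorem 3.1.** *Let $Y$ be an integral scheme, projective and flat over $R$, of relative dimension $n$. Let $\mathcal M$ be a big and semiample line bundle on $Y$. Every class in $H^n_{\mathfrak m}(Y,\mathcal M^{-1})$ becomes zero on some finite cover $Y'\to Y$ with $Y'$ normal and integral.*

**Proposition 3.2.** *Let $P$ be an ample $\mathbb Q$-divisor on $S$, and let $N$ be an admissible integral divisor on $X$. If $P\preceq N$, then*
$$T(P)\subset\operatorname{Res}(K+N).$$

*Proof.* **Step 1: a semiample divisor.** Take $r$ as in the definition of $\preceq$. Let $\mu:Y\to X$ be the normalized blow-up of the fractional ideal generated by $H^0(X,rN)$. On $Y$ these functions generate an invertible sheaf $\mathcal O_Y(M)$. The divisor $M$ is base point free, and $\mu_*M\le rN$.

Since $\operatorname{Res}(rN)\ne0$, the fractional ideal is trivial at the generic point of $Z$. For the rest of the proof, $Z$ denotes its strict transform. It is not in the support of $M$, and $\mathcal O_Z(M|_Z)$ is generated by $\operatorname{Res}(rN)$. So the hypothesis says that
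$$M|_Z\ge rP\tag{6}$$
after pullback to a normal projective model $\tilde S$ dominating $Z$ and $S$.

In particular $M|_Z$ is big. Since $M$ is nef, $(M^n\cdot Y_\eta)=(M^n\cdot Y_0)\ge(M^n\cdot Z)>0$. Thus $M$ is big.

**Step 2: the obstruction.** Put $E=\lceil M/r\rceil$. Since $N$ is integral, $\mu_*E\le N$. Let $\mathcal G\subset k(Z)$ be the image of $\mathcal O_Y(-E)$ under restriction to the generic point of $Z$. It is a coherent $\mathcal O_Z$-module, and the sequence
$$0\to\mathcal O_Y(-E-Z)\to\mathcal O_Y(-E)\to\mathcal G\to0$$
is exact. It gives an exact sequence
$$H^n_{\mathfrak m}(Y,\mathcal O_Y(-E))\xrightarrow{\ \alpha\ }H^n(Z,\mathcal G)\to H^{n+1}_{\mathfrak m}(Y,\mathcal O_Y(-E-Z)).$$
By Grothendieck duality and local duality over $R$, the Matlis dual of the second map is the adjunction map
$$H^0(Y,\omega_Y(Z+E))\to\operatorname{Hom}_Z(\mathcal G,\omega_Z)=H^n(Z,\mathcal G)^*.\tag{7}$$
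Only top-degree cohomology is dualized, so no Cohen–Macaulay hypothesis is needed.

Since $\omega_Z$ is torsion free, the target of (7) embeds in the rational $n$-forms on $Z$. Under this embedding, (7) is the residue map. By exactness, its image consists of the functionals that vanish on the finite-dimensional space $W=\operatorname{im}\alpha$.

**Step 3: killing the obstruction.** Adjoin $r$-th roots of finitely many local equations of $M$. This gives a normal finite cover $\rho:Y'\to Y$ on which $M'=\rho^*M/r$ is Cartier. It is big and semiample. Since $E\ge M/r$, pullback of functions gives a map
$$\mathcal O_Y(-E)\to\rho_*\mathcal O_{Y'}(-M').$$
Choose finitely many classes whose images under $\alpha$ span $W$. By Theorem 3.1, after enlarging $Y'$, they all map to zero in $H^n_{\mathfrak m}(Y',\mathcal O_{Y'}(-M'))$.

Choose a prime divisor $Z'\subset Y'$ over $Z$. The map above induces a map $\mathcal G\to\rho_*\mathcal O_{Z'}(-M')$, compatible with restriction to $Z$ and $Z'$. Hence $W$ maps to zero in $H^n(Z',\mathcal O_{Z'}(-M'))$.

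Take a normal projective variety $S'$ with compatible generically finite surjections to $Z'$ and $\tilde S$. Let $\pi:S'\to S$ be the induced map. After a further finite cover, $\pi^*P$ is an integral Cartier divisor. By (6), $\mathcal O_{S'}(-M')\subset\mathcal O_{S'}(-\pi^*P)$. Therefore $W$ is killed by the pullback map
$$H^n(Z,\mathcal G)\to H^n(S',\mathcal O_{S'}(-\pi^*P)).$$
The transpose of this map is
$$\operatorname{Tr}:H^0(S',\omega_{S'}(\pi^*P))\to\operatorname{Hom}_Z(\mathcal G,\omega_Z).$$
So every such trace lies in the image of (7). By Lemma 2.3, every element of $T(P)$ is the residue of a section of $\omega_Y(Z+E)$. As $\mu_*E\le N$, that section pushes forward to an element of $H^0(X,K+N)$. ∎

## 4. The induction

We work in one of two situations.

* **(I)** $X$, $Z$ and $S$ are as in Section 3, and $\Delta=0$, $\Delta_S=0$.
* **(II)** $(X,\Delta)$ is a log smooth family over $R$, the components of $\Delta$ are pairwise disjoint, and $S=Z=X_0$. A subscript $S$ denotes restriction to $S$. Note that $K|_S=K_S$.

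The next lemma is needed only for the boundary.

**Lemma 4.1.** *In situation (II), let $\Gamma$ be a reduced sum of components of $\Delta$. Let $(P,N)$ be free with $P$ ample. Suppose that $D=N_S-P$ is effective and has no component in common with $\Gamma_S$. Then there is $G\ge0$, with no component in common with $\Gamma_S$, such that*
$$P+\varepsilon\Gamma_S-\varepsilon G\preceq N+\Gamma\qquad\text{for all small rational }\varepsilon>0.$$

*Proof.* On each component of $\Gamma_S$, choose a closed point $x_i\notin\operatorname{Supp}D$. These are not base points of $|N|$. Let $\mu:Y\to X$ be the normalized blow-up of the base ideal of $|N|$, and write $\mu^*N=M+F$ for the moving and fixed parts. Then $\mu$ is an isomorphism near each $x_i$, and $x_i\notin F$.

A base point free subspace of $H^0(S,P)$ defines a finite morphism on $S$. Hence the morphism defined by $|M|$ is quasi-finite at each $x_i$. Let $\psi:Y\to\bar Y$ be its Stein factorization, so that $M\sim\psi^*\bar M$ with $\bar M$ ample. By Zariski's main theorem, $\psi$ is an isomorphism over a neighbourhood of each $\psi(x_i)$.

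For $c\gg0$, the sheaf $\psi_*\mathcal O_Y(\mu^*\Gamma)\otimes\mathcal O(c\bar M)$ is globally generated. So no $x_i$ is a base point of $|cN+\Gamma|$. Since $k$ is infinite, some section $g\in H^0(X,cN+\Gamma)$ is nonzero at all the $x_i$. Then
$$G=\operatorname{div}\bar g+cN_S+\Gamma_S$$
is effective and has no component in common with $\Gamma_S$. By (5),
$$cP+\Gamma_S-G\le-\operatorname{div}\bar g\preceq cN+\Gamma.$$
For $\varepsilon<1/c$, add $\varepsilon$ times this relation to $(1-c\varepsilon)$ times $P\preceq N$. This gives $P+\varepsilon\Gamma_S-\varepsilon G\preceq N+\varepsilon\Gamma\le N+\Gamma$. ∎

Let $L$ be an admissible integral divisor and let $s\in k(S)^*$. Say that $s$ *almost lifts to $L$* if there is an admissible divisor $A'\ge0$ such that
$$-\operatorname{div}s\preceq L+\tfrac1\ell A'\qquad\text{for all }\ell\ge1.$$
This condition depends on $S$ only through $k(S)$. If $s^c$ almost lifts to $cL$ for some $c\geq1$, then $s$ almost lifts to $L$.

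**Proposition 4.2.** *In situation (I) or (II), let $m\geq1$ be such that $m\Delta$ is integral. Let $(B_S,B)$ be a free pair, with $B_S=B|_S$ in situation (II). Put*
$$L=m(K+\Delta)+B,\qquad L_S=m(K_S+\Delta_S)+B_S.$$
*Let $0\ne s\in H^0(S,L_S)$, and suppose that $D=\operatorname{div}s+L_S$ has no component in common with $\Delta_S$. Then $s$ almost lifts to $L$.*

*Proof.* For a free pair $(A'_S,A')$ of effective divisors and $j\ge0$, define
$$\begin{aligned}
N_j&=A'+jK+\lfloor j\Delta\rfloor+\lfloor j/m\rfloor B,\\
P_j&=A'_S+jK_S+\lfloor j\Delta_S\rfloor+\lfloor j/m\rfloor(B_S-D).
\end{aligned}$$
Then $P_{j+m}=P_j-\operatorname{div}s$, so the $P_j$ lie in finitely many linear equivalence classes. Choose $A'_S$ so ample that
$$P_j-nH\quad\text{and}\quad P_j-D-nH\quad\text{are ample for all }j.$$
In situation (I), a suitable $A'$ exists by the remark after (5). In situation (II), take $A'$ sufficiently ample and $A'_S=A'|_S$. Then $N_j|_S-P_j=\lfloor j/m\rfloor D$.

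We claim that $(P_j,N_j)$ is free for every $j$. This holds for $j=0$. Assume it for $j$. Put
$$\Gamma=\lfloor(j+1)\Delta\rfloor-\lfloor j\Delta\rfloor,$$
which is a reduced sum of components of $\Delta$. Let $\delta=1$ if $m$ divides $j+1$, and $\delta=0$ otherwise.

If $\Gamma\ne0$, take $G$ from Lemma 4.1. If $\Gamma=0$, take $G=0$. Since $D\ge0$, in both cases
$$P_j-\delta D+\varepsilon\Gamma_S-\varepsilon G\preceq N_j+\Gamma$$
for small $\varepsilon>0$, and the left side is ample. Consider the space
$$T(P_j-\delta D+\varepsilon\Gamma_S-\varepsilon G).$$
By Proposition 3.2, it lies in $\operatorname{Res}(K+N_j+\Gamma)$. By Lemma 2.1, it is a base point free subspace of $H^0(S,K_S+P_j-\delta D+\Gamma_S)$. So the pair
$$(K_S+P_j-\delta D+\Gamma_S,\ K+N_j+\Gamma)$$
is free. Adding $\delta(B_S,B)$ gives $(P_{j+1},N_{j+1})$, which proves the claim.

For $j=\ell m$ the claim gives
$$-\ell\operatorname{div}s\le A'_S-\ell\operatorname{div}s=P_{\ell m}\preceq N_{\ell m}=\ell L+A'.$$
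Divide by $\ell$. ∎

## 5. Making the twist uniform

The divisor $A'$ above depends on $m$, $\Delta$ and $B$. We now remove this dependence.

**Proposition 5.1.** *In the setting of Section 3, let $C$ be an effective ample admissible Cartier divisor. For every sufficiently large integer $a$, there is a nonzero $\beta\in\operatorname{Res}(aC)$ with the following property. If $s$ almost lifts to an admissible integral divisor $L$, then*
$$\beta s\in\operatorname{Res}(L+aC).$$

*Proof.* Fix a free pair $(H,H_X)$, and take $\beta_0$ from Lemma 2.2. Put
$$A_0=K+(n+1)H_X+C.$$
None of these choices involves $s$ or $L$.

Suppose that $-\operatorname{div}s\preceq L+A'/\ell$ for all $\ell$. Choose $c$ so that $\mathcal O_X(cC-A')$ is globally generated. Then there is $g\in H^0(X,cC-A')$ with $\bar g\ne0$. Let $G$ be the divisor of zeros of the rational function $\bar g$. By (5), $-G\preceq cC-A'$. Adding our relations gives, for $\ell\ge c$,
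$$(n+1)H-\tfrac1\ell G-\operatorname{div}s\ \preceq\ (n+1)H_X+L+\tfrac c\ell C\ \le\ (n+1)H_X+L+C.$$
For large $\ell$, the left side is ample and $\beta_0\in T((n+1)H-G/\ell)$. By (3) and Proposition 3.2,
$$\beta_0s\in\operatorname{Res}(L+A_0).$$

For $a\gg0$, choose $u\in H^0(X,aC-A_0)$ with $\bar u\ne0$, and put $\beta=\bar u\beta_0$. Then $\beta s\in\operatorname{Res}(L+aC)$. Taking $s=1$ and $L=0$ shows that $\beta\in\operatorname{Res}(aC)$. ∎

## 6. Proofs of the main results

### Proof of Theorem A

The first inequality is upper semicontinuity. For the second, we extend $R$ to a complete DVR with algebraically closed residue field. This does not change the dimensions involved. The divisor $A$ will be a multiple of any prescribed ample divisor, so it can be defined over the original ring.

Take $S=Z=X_0$. Since $Z$ is principal, $K\sim K_X$, and we may assume that $B$ is admissible. Fix an effective ample admissible divisor $C$ such that $C+\Lambda'$ is ample for every reduced divisor $0\le\Lambda'\le\Lambda$.

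It suffices to prove that *every nonzero $s\in H^0(S,L|_S)$ almost lifts to $L+C$*. Proposition 5.1 and (4) then give the theorem with $A=(a+1)C$.

**Reduction to coefficients less than one.** Write
$$L+C=m(K+\Delta_1)+B_1,\qquad \Delta_1=\Delta-\tfrac1m\lfloor\Delta\rfloor,\qquad B_1=B+C+\lfloor\Delta\rfloor.$$
Then $\lfloor\Delta_1\rfloor=0$, $B_1$ is ample, and $s\in H^0(S,(L+C)|_S)$. Keeping $\Delta_1$ fixed, replace $(s,m,B_1)$ by $(s^c,cm,cB_1)$ for large $c$. We may thus assume that $B_1$ is base point free. We must show that $s$ almost lifts to $m(K+\Delta_1)+B_1$.

**Separating the components.** There is a sequence of blow-ups $\rho:X'\to X$ with $R$-smooth centres, and a log smooth family $(X',\Delta')$, such that $m\Delta'$ is integral, the components of $\Delta'$ are disjoint, and
$$\rho_*\Delta'=\Delta_1,\qquad K'+\Delta'\ge\rho^*(K+\Delta_1).$$
Here $K'$ is defined by the same form $\theta$.

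To construct it, choose two meeting components whose coefficients $b,b'$ have the largest sum. Blow up their intersection, and give the exceptional divisor the coefficient $\max(0,b+b'-1)$. This is less than $\min(b,b')$. The chosen components become disjoint, and every new meeting pair has a smaller coefficient sum. These sums lie in $\frac1m\mathbb Z_{>0}$, so the process terminates.

**Removing the boundary components along which $s$ vanishes.** Let $S'=X'_0$ and write $\Delta'=\sum b_i\Delta'_i$. Each $\Delta'_i$ is connected, smooth and proper over the complete ring $R$. So $\Delta'_i|_{S'}$ is irreducible. The divisor
$$D'=\operatorname{div}s+\big(m(K'+\Delta')+\rho^*B_1\big)|_{S'}$$
is effective. Let $d_i$ be its coefficient along $\Delta'_i|_{S'}$, and put
$$\Theta=\sum_i\max(0,\,b_i-d_i/m)\,\Delta'_i.$$
Then $m\Theta$ is integral. The divisor $D'-m(\Delta'-\Theta)|_{S'}$ is effective and has no component in common with $\Theta|_{S'}$.

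Proposition 4.2, in situation (II), shows that $s$ almost lifts to $m(K'+\Theta)+\rho^*B_1$ on $X'$. For every $\mathbb Q$-divisor $N$ on $X'$ we have $H^0(X',N)\subset H^0(X,\rho_*N)$. Since $\rho_*\Theta\le\Delta_1$, it follows that $s$ almost lifts to $m(K+\Delta_1)+B_1$ on $X$. ∎

### Proof of Corollary B

First let the base be a DVR of residue characteristic $p>0$. We may take $A$ very ample. Restriction to a member of $|A_\eta|$ gives
$$h^0(X_\eta,mN+A)\le h^0(X_\eta,mN)+O(m^{n-1}).$$
Theorem A, applied with the nef divisor $mB$, now gives (1). Hence the volumes agree.

If one fibre is of general type, then so is $X_\eta$. So $cK_{X_\eta}-A_\eta$ has a nonzero section for some $c$, and Theorem A gives (2).

For every $b\ge0$, Theorem A also gives
$$h^0(X_\eta,mN+bA)\le h^0(X_0,mN+bA)\le h^0(X_\eta,mN+(b+1)A).$$
On either fibre, multiples of $A$ suffice to compute $\kappa_\sigma$. So the numerical dimensions agree.

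Now let $T$ be arbitrary. It suffices to prove that the invariants are locally constant. By continuity of the volume, we may assume in part 1 that $B$ is relatively ample. Locally on $T$, all the data are pulled back from a scheme of finite type over $\mathbb Z$. The invariants are unchanged by field extension, so we may assume that $T$ itself is of finite type over $\mathbb Z$.

Every specialization from a point of $T$ to a closed point is realized by a DVR of positive residue characteristic. Thus the invariants at $t$ equal those at every closed point of $\overline{\{t\}}$. They are therefore constant on each irreducible component. This proves parts 1 and 3.

Part 2 follows from part 1. Bigness means positive volume, and pseudoeffectivity means positive volume after adding every positive rational multiple of a fixed ample class. ∎

### Proof of Corollary C

The displayed chain follows from semicontinuity, the definition of $\kappa_\sigma$, and Corollary B. If $N=K_{X_\eta}+\Delta_\eta$ is not pseudoeffective, then $\kappa_\sigma(N)=-\infty$.

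Otherwise, let $(Y,\Delta_Y)$ be a good minimal model of the geometric generic fibre. Let $g:Y\to V$ be the fibration defined by the semiample divisor $N_Y=K_Y+\Delta_Y$. On a common model, $N=N_Y+E$ with $E$ effective and exceptional over $Y$. Hence $\kappa(N)=\dim V$.

For a divisor $A$, let $A_Y$ be the pushforward to $Y$ of its pullback to the common model. For sufficiently divisible $m$, the projection formula for $g$ gives
$$h^0(mN+A)\le h^0(Y,mN_Y+A_Y)=O(m^{\dim V}).$$
So $\kappa_\sigma(N)\le\kappa(N)$, and the chain consists of equalities. ∎

### Proof of Theorem D

Let $Z_i$ be the component birational to $S_i$. Choose an effective ample Cartier divisor $C$ containing no $Z_i$. Take $A=aC$, with $a$ large enough for Proposition 5.1 to apply to every $(X,Z_i,S_i)$.

Apply Proposition 4.2 in situation (I) with $B=0$, and then Proposition 5.1. The global sections of
$$\mathcal L_i=\mathcal O_X\big(m(K_X+Z_i)+A\big)$$
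therefore span a $k$-subspace of dimension at least $P_m(S_i)$ in $\mathcal L_i\otimes k(Z_i)$.

Put $\mathcal L=\mathcal O_X(m(K_X+\sum_jZ_j)+A)$. The inclusion $\mathcal L_i\subset\mathcal L$ is an isomorphism at the generic point of $Z_i$. For $j\ne i$, it induces the zero map to $\mathcal L\otimes k(Z_j)$. Hence the image of
$$H^0(X,\mathcal L)\otimes_Rk\to\bigoplus_i\mathcal L\otimes k(Z_i)$$
has dimension at least $\sum_iP_m(S_i)$. The source has dimension $h^0(X_\eta,mK_{X_\eta}+A)$. This proves the first inequality. Dividing by $m^n/n!$ and passing to the limit gives the inequality of volumes.

Finally, let $B_{S_i}$ be any very ample divisor on $S_i$, and choose a free pair $(B_{S_i},B)$. Propositions 4.2 and 5.1, together with (4), give
$$h^0(S_i,mK_{S_i}+B_{S_i})\le h^0(X_\eta,mK_{X_\eta}+B+A)\qquad\text{for all }m\ge1.$$
Therefore $\kappa_\sigma(K_{S_i})\le\kappa_\sigma(K_{X_\eta})$. ∎

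## References

* [BBS] F. Bernasconi, I. Brivio, L. Stigant, *Abundance theorem for threefolds in mixed characteristic*, Math. Ann. 388 (2024).
* [Bh] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.
* [BMP] B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, Publ. Math. IHÉS 138 (2023).
* [BST] M. Blickle, K. Schwede, K. Tucker, *F-singularities via alterations*, Amer. J. Math. 137 (2015).
* [Br1] I. Brivio, *Invariance of plurigenera fails in positive and mixed characteristic*, arXiv:2011.10226.
* [Br2] I. Brivio, *Invariance of plurigenera and good minimal models*, arXiv:2207.08107.
* [EH] A. Egbert, C. Hacon, *Invariance of certain plurigenera for surfaces in mixed characteristics*, arXiv:1609.08709.
* [HH] M. Hochster, C. Huneke, *Infinite integral extensions and big Cohen–Macaulay algebras*, Ann. of Math. 135 (1992).
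* [HL] Z. Hu, K. Liu, *Invariance of log plurigenera in families of compact Kähler manifolds*, arXiv:2611.34933.
* [HM] C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type II*, J. Amer. Math. Soc. 23 (2010).
* [HMX] C. Hacon, J. McKernan, C. Xu, *On the birational automorphisms of varieties of general type*, Ann. of Math. 177 (2013).
* [HW] C. Hacon, J. Witaszek, *On the relative minimal model program for fourfolds in positive and mixed characteristic*, Forum Math. Pi 11 (2023).
* [Ke] D. Keeler, *Fujita's conjecture and Frobenius amplitude*, Amer. J. Math. 130 (2008).
* [KMM] S. Keel, K. Matsuki, J. McKernan, *Log abundance theorem for threefolds*, Duke Math. J. 75 (1994).
* [Ko] J. Kollár, *Families of stable 3-folds in positive characteristic*, Épijournal Géom. Algébrique 7 (2023).
* [KU] T. Katsura, K. Ueno, *On elliptic surfaces in characteristic p*, Math. Ann. 272 (1985).
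* [LPWZ] Y. Li, M. Păun, Z. Wang, X. Zhou, *Psh variation of singular Kähler–Einstein metrics and invariance of plurigenera for smooth Kähler families*, arXiv:2610.07826.
* [O1] OpenAI, *Minimal models and Mori fibre spaces for generalized log canonical Q-pairs*, preprint, September 2026, github.com/openai/math.
* [O2] OpenAI, *Log abundance in characteristic zero*, preprint, September 2026, github.com/openai/math.
* [Pa] M. Păun, *Siu's invariance of plurigenera: a one-tower proof*, J. Differential Geom. 76 (2007).
* [Sc] K. Schwede, *A canonical linear system associated to adjoint divisors in characteristic p > 0*, J. Reine Angew. Math. 696 (2014).
* [Si1] Y.-T. Siu, *Invariance of plurigenera*, Invent. Math. 134 (1998).
* [Si2] Y.-T. Siu, *Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type*, in Complex Geometry (Göttingen, 2000), Springer, 2002.
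* [Ta] S. Takayama, *On the invariance and lower semi-continuity of plurigenera of algebraic varieties*, J. Algebraic Geom. 16 (2007).
* [Ts] H. Tsuji, *Deformation invariance of plurigenera*, Nagoya Math. J. 166 (2002).
* [TY] T. Takamatsu, S. Yoshikawa, *Minimal model program for semi-stable threefolds in mixed characteristic*, J. Algebraic Geom. 32 (2023).
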